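\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\m}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\lap}{\Delta}
\newcommand{\grad}{\nabla}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

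\title{\bf Flexibility of complete Ricci flow on three-manifolds:
Universal initial metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parskip=8pt

\begin{abstract}
We show that in three dimensions the initial metric of a smooth complete
Ricci flow can carry almost no information about the flow. We construct one
complete metric on $\R^3$ whose complete Ricci flows approximate, after
rescaling and uniformly on the whole space, every Ricci flow that is
uniformly equivalent to the Euclidean metric with bounded derivatives.
Without rescaling, and on any open three-manifold, an entire bounded family
of flows can be approximated from a single initial metric. The construction
uses contracting cusps to bring in area from infinity.
\end{abstract}

\section{Introduction}
\label{intro}

A Ricci flow on a manifold $\m$ is a family of metrics $g(t)$ solving
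\begin{equation}
\partial_t g=-2\,\Ric[g],
\end{equation}
and it is complete if each $g(t)$ is complete. Our flows are always smooth on
$\m\times[0,T]$, so they attain their initial metrics in the classical sense.
A complete metric of bounded curvature generates a complete flow of bounded
curvature, by Shi \cite{shi}, and only one, by Chen and Zhu \cite{CZ}. We
are concerned with how much of the flow the initial metric determines when
curvature bounds are abandoned.

Topping \cite{revcusp} discovered that a hyperbolic cusp can be capped off
at infinity and contracted in an arbitrarily short time. This gave
nonuniqueness for a generalised notion of initial condition, in which the
surface may gain points. On a fixed surface, by contrast, he later proved
that complete Ricci flows are unique with no hypothesis at all
\cite{ICRF}. In higher dimensions, Lee \cite{lee} proved uniqueness among
flows with $|\Rm|\leq C/t$. Uniqueness among all complete flows is known for
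a short time when the initial metric is well behaved. Chen \cite{chen}
treated noncollapsed three-manifolds of bounded nonnegative curvature, and
Huang and Peng \cite{HP} recently treated, in every dimension, metrics with
lower bounds on the Ricci curvature and injectivity radius.

We show that for general initial metrics, dimension three lies at the
opposite extreme from dimension two. The flows leaving one complete metric
can be prescribed in advance, up to an arbitrarily small error, and need
bear no resemblance to each other. The error is measured as follows.

\begin{defn}
\label{shadowdef}
Let $g(t)$ and $\tilde g(t)$ be Ricci flows on $\m$ for $t\in[0,T]$. Then
$\tilde g$ \emph{$\ep$-shadows} $g$ if there is a diffeomorphism $\Phi$ of
$\m$ such that, with respect to $g(t)$,
$$\big|\grad^k\big(\Phi_*\tilde g(t)-g(t)\big)\big|\leq\ep
\qquad\text{on }\m\times[\ep,T],\text{ for all }k\leq1/\ep.$$
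\end{defn}

The approximation is required on the whole manifold, so it cannot be
arranged by planting different geometries far apart and moving a base point.

A complete metric has \emph{bounded geometry} if its injectivity radius is
positive and each $\grad^k\Rm$ is bounded. Another metric, or flow, is
\emph{tame} relative to it if it is uniformly equivalent to it and has
bounded covariant derivatives of every order. On $\R^3$ the default
reference is the Euclidean metric $g_E$.

\begin{thm}
\label{universalthm}
There is a smooth complete metric $g_0$ on $\R^3$ with the following
property. Given any tame Ricci flow $g(t)$ on $\R^3$, $t\in[0,T]$, and any
$\ep>0$, there exist $\la>0$ and a smooth complete Ricci flow $\tilde g(t)$,
$t\in[0,\la^2T]$, with $\tilde g(0)=g_0$, such that
$\la^{-2}\tilde g(\la^2t)$ $\ep$-shadows $g(t)$.
\end{thm}

This will be deduced from our main result, which involves no rescaling and
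holds on every open three-manifold.

\begin{thm}
\label{mainthm}
Let $\m$ be a connected noncompact three-manifold, and let $\F$ be a set of
complete Ricci flows on $\m$, for $t\in[0,1]$. Suppose that
\begin{compactenum}[(i)]
\item the flows have bounded geometry, uniformly in $t$ and over $\F$;
\item their initial metrics form a bounded set in $C^\infty_{loc}$;
\item there is a complete metric $g_*$ such that the eigenvalues
$\la_1\geq\la_2\geq\la_3$ of each initial metric with respect to $g_*$
satisfy $\la_1\leq\la_2\la_3$.
\end{compactenum}
Then for each $\ep>0$ there is a smooth complete metric $g_0$ on $\m$ such
that every flow in $\F$ is $\ep$-shadowed by a smooth complete Ricci flow
$\tilde g(t)$, $t\in[0,1]$, with $\tilde g(0)=g_0$. Each of these flows has
bounded curvature on $\m\times[\tau,1]$ for every $\tau>0$.
\end{thm}

Hypothesis (iii) holds whenever the initial metrics are uniformly equivalent
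to one another, since $g_*$ can then be a small multiple of any one of them.
For instance, given a metric of bounded geometry, $\F$ can consist of
\emph{all} flows that are tame relative to it with given bounds.

The theorem also applies to flows with quite different geometry at infinity.
In geodesic polar coordinates, Euclidean space, hyperbolic space and the
Bryant soliton satisfy (iii), with $g_*$ the Bryant metric.

\begin{cor}
For each $\ep>0$ there are three smooth complete Ricci flows on $\R^3$, with
the same initial metric, which $\ep$-shadow respectively static Euclidean
space, expanding hyperbolic space and the Bryant soliton.
\end{cor}

Taking products with Euclidean spaces, we see in particular that the
uniqueness theorem of \cite{ICRF} is false in every dimension above two.

The mechanism is the following. Suppose that a bulb is joined to a surface
by a very long thin neck. The neck contracts like the cusps of
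\cite{revcusp}, and the net effect is that the area of the bulb is handed to
the surface, in a time that does not depend on the length of the neck. Now
multiply by a line, and warp the product so that the line is extremely short
on the bulb. The area of the bulb then evens out almost at once along a
great length of the line. The amount of area delivered at a given place is
therefore decided by the initial metric very far away. With many such necks,
pointing in many directions, we trade a difference between two initial
metrics on a compact set for a difference outside it. Iterating pushes the
difference out to infinity.

Bulbs were used to delay the contraction of a cusp by Topping \cite{HCT},
and the principle that two-dimensional Ricci flow sees its initial data as a
distribution of area is that of Topping and Yin \cite{TY}. We write a change
of metric as a succession of primitive changes, in the manner of Nash
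\cite{nash}. Modifications along thin tubes that the flow quickly forgets
appear in the work of Lee, Naber and Neumayer \cite{LNN}. To insert
contracting cusps into a given flow we need a stability estimate whose
constant is only polynomial in the curvature. We derive one from the
inequality of Anderson and Chow \cite{AC}, which is also central to the
stability theory of Bamler and Kleiner \cite{BK}.

Section \ref{pertsect} contains this perturbation theory. The model flow is
built in Section \ref{modelsect}. Section \ref{forgetsect} prepares a
general metric to receive the model, and both theorems are proved in Section
\ref{proofsect}.

\section{Perturbing three-dimensional Ricci flows}
\label{pertsect}

\subsection{Standard estimates}

Until the final limit is taken, every metric will be tame relative to some
metric of bounded geometry, and \emph{its} Ricci flow means Shi's solution.
This flow inherits the symmetries of the initial metric, and exists and
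remains tame as long as its curvature is bounded. In particular, the maximum
principle applies to bounded quantities. We write $\Box=\partial_t-\lap$.

Let $G(t)$, $t\in[0,T]$, be a tame family of metrics with \emph{defect}
$E:=\partial_tG+2\Ric[G]$. We normalise so that
\begin{equation}
\label{normalised}
|\grad^k\Rm|\leq1,\qquad|\grad^kE|\leq\de\qquad\text{for }k\leq10.
\end{equation}
The Ricci flow from a nearby tame metric $G(0)+h(0)$ can be written
$\vph_t^*(G+h)$. Here $\vph_t$ is the flow of $-W$, where
$W^k=(G+h)^{ij}(\Gamma_{ij}^k[G+h]-\Gamma^k_{ij}[G])$, and $h$ solves the
Ricci--DeTurck equation
\begin{equation}
\label{RDT}
\begin{aligned}
\partial_th={}&(G+h)^{ij}\grad_i\grad_jh+2\Rm(h)-\Ric\circ h-h\circ\Ric\\
&-E+O(|\Rm||h|^2+|\grad h|^2).
\end{aligned}
\end{equation}
The connection and curvature are those of $G(t)$, and $\Rm(G)=\Ric$.

\begin{lemma} (cf. \cite{shi,simon}, \cite[Appendix A]{BK}.)
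\label{shortlemma}
There are universal $\eta_0>0$ and $C$ such that if \eqref{normalised} holds
with $T\leq1$, and $\sup|h(0)|\leq\de\leq\eta_0$, then $h$ exists on $[0,T]$
and
$$|\grad^kh|\leq C\de\,t^{-k/2}\qquad\text{for }k\leq2.$$
If $E=0$, the same holds for every $k$, with constants depending on bounds
for higher derivatives of $\Rm$. In this case also
$\int\chi|h(t)|^2\leq C\int\chi|h(0)|^2$ for every positive integrable
Lipschitz function $\chi$ with $|\grad\chi|\leq100\chi$.
\end{lemma}

\begin{proof}
As long as $|h|$ is small, \eqref{RDT} gives
$$\big(\partial_t-(G+h)^{ij}\grad_i\grad_j\big)|h|^2
\leq-|\grad h|^2+C|h|^2+C|E|^2.$$
The maximum principle shows that $|h|\leq C\de$. The usual interior
estimates, applied after pulling back by the exponential map, give the
derivative bounds and allow the solution to be continued. For the last
assertion, multiply by $\chi$ and integrate by parts. The resulting terms
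$C\chi(|h||\grad h|^2+|h||\grad h|)$ are absorbed by the right-hand side.
\end{proof}

We fix a universal constant $\eta\in(0,\eta_0/10]$. It will have to satisfy
one more universal smallness condition, in Section \ref{slabsect}.

\begin{lemma}
\label{L2lemma}
For each $\ka>0$ there are $\de,\tau\in(0,1)$ with the following property.
Let $g$ be a metric on a three-manifold with injectivity radius at least $r$
and $|\grad^k\Rm|\leq r^{-2-k}$ for $k\leq10$. Let $g'$ be tame, with
$$|g'-g|\leq\eta_0,\qquad\int_{B(x,r)}|g'-g|^2\leq\de r^3
\quad\text{for all }x.$$
Then the flow from $g'$ exists up to time $\tau r^2$, and
$|\vph_*g'(\tau r^2)-g|\leq\ka$ for a diffeomorphism $\vph$ that moves no
point further than $r$.
\end{lemma}

\begin{proof}
Take a small universal multiple of $r$ as the unit of length, so that the
flow $G$ from $g$ satisfies \eqref{normalised} on $[0,1]$. Lemma
\ref{shortlemma}, with $\chi=e^{-3\dist(x,\cdot)}$, bounds the integral of
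$|h(\tau)|^2$ over each unit ball by $C\de$. By the gradient bound,
$|h|\geq|h(x)|/2$ on a ball about $x$ of radius $c|h(x)|\sqrt\tau$. Hence
\begin{equation}
\label{supfromL2}
\sup|h(\tau)|^5\leq C\tau^{-3/2}\de.
\end{equation}
Since $|G(\tau)-g|\leq C\tau$ and $\int_0^\tau|W|\,dt\leq C\sqrt\tau$, we
can choose first $\tau$ and then $\de$.
\end{proof}

We use Perelman's pseudolocality theorem \cite[\S10.3]{P1} in the form given
by Lu \cite{lu}; see also \cite{CTY}. If a complete three-dimensional flow
of bounded curvature initially has $|\Rm|\leq r^{-2}$ on a ball $B(x,r)$ of
volume at least $vr^3$, then $|\Rm|\leq(cr)^{-2}$ on $B_{g(t)}(x,cr)$ for
$t\leq(cr)^2$, where $c=c(v)>0$. Shi's local estimates then bound all
derivatives of the flow near $x$, down to $t=0$, in terms of the initial
metric on $B(x,r)$. If that ball is Euclidean, all time derivatives vanish
there at $t=0$, and Taylor's theorem gives:

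\begin{lemma}
\label{flatlemma}
If $B_{g(0)}(x,r)$ is isometric to a Euclidean ball, then for all $k$ and
$l$ we have $|\partial^k(g(t)-g(0))|(x)\leq C_{k,l}\,r^{-k}(t/r^2)^l$, as
long as the flow exists and $t\leq r^2/C$.
\end{lemma}

\subsection{Polynomial stability}

By Hamilton--Ivey pinching (see \cite{CXZ}), a complete three-dimensional
flow with $|\Rm|\leq1$ initially satisfies
$R\geq|\nu|(\ln|\nu|+\ln(1+t)-C)$ wherever the least eigenvalue $\nu$ of its
curvature operator is negative. Thus, for a universal $C_*$,
\begin{equation}
\label{pinching}
|\Rm|\leq C_*\Big(R+\frac{C_*}{1+t}\Big).
\end{equation}

\begin{prop}
\label{stabprop}
There is a universal $A\geq1$ with the following property. Suppose that
$G(t)$ is three-dimensional and satisfies \eqref{normalised} and
\eqref{pinching}, and that $\sup|h(0)|\leq\de\leq(2+T)^{-2A}$. Then $h$
exists on $[0,T]$, and $|h|\leq(2+T)^A\de$.
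\end{prop}

\begin{proof}
Let $V$ be the maximum of $2\langle\Rm(k),k\rangle$ over symmetric tensors
$k$ of unit length. The algebraic inequality of Anderson and Chow
\cite[\S\S3--4]{AC} says that $VR\leq2|\Ric|^2$ for every three-dimensional
curvature tensor. Put $\varrho=2C_*/(1+t)$. By \eqref{pinching},
$$R+\varrho\geq\varrho/2,\qquad
V(R+\varrho)\leq2|\Ric|^2+C\varrho(R+\varrho).$$
Also $\Box R\geq2|\Ric|^2-C\de$. So $\psi:=(1+t)^{A_0}(R+\varrho)$ satisfies
$$\psi\geq1,\qquad
(\Box-V)\psi\geq(1+t)^{A_0}\Big(\frac{A_0-C}{(1+t)^2}-C\de\Big)\geq1,$$
for a large universal $A_0$.

Consider the maximal interval on which $h$ exists and $|h|\leq\sqrt\de$.
Lemma \ref{shortlemma} gives $|h|\leq C\de$ for $t\leq1$, and
$|\grad h|+|\grad^2h|\leq C\sqrt\de$ for $t\geq1$. For $t\geq1$, equation
\eqref{RDT} therefore implies that $(\Box-V)|h|\leq C\de$ wherever $h\neq0$.
By the maximum principle, $|h|\leq C\de\psi\leq C\de(1+T)^{A_0}$. For large
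$A$ this is less than $\sqrt\de/2$, so the interval is all of $[0,T]$.
\end{proof}

A \emph{tube} is a proper embedding of $\overline D\times\R$, with
$D\subset\R^2$ a disc, under which the metric pulls back to a tame one. Its
coordinates are written $(x,z)$, and it is \emph{flat} if the metric is
$|dx|^2+dz^2$. We write $O(n^{-\infty})$ for a quantity that decays faster
than every power of $n$.

\begin{cor}
\label{gluecor}
Let $g$ contain a flat tube with cross-section $D$, and let $D'\Subset D$.
Let $G_n(t)$, $t\in[0,T/n^2]$, be tame Ricci flows on $\R^3$, with $G_n(0)$
Euclidean outside $D'\times\R$ and each $|\grad^k\Rm|$ bounded by a power of
$n$. Let $\chi\in C_c^\infty(D,[0,1])$ equal $1$ near $\overline{D'}$, and
put
$$\hat G_n(t)=\chi G_n(t)+(1-\chi)g(t).$$
Then for large $n$ the Ricci flow from $\hat G_n(0)$ exists on $[0,T/n^2]$.
It equals $\vph_t^*(\hat G_n+h)$, where $\sup|h|$ and $\int\sup|W|\,dt$ are
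$O(n^{-\infty})$. The same holds for finitely many disjoint tubes at once.
\end{cor}

\begin{proof}
By Lemma \ref{flatlemma}, both flows are within $O(n^{-\infty})$ of the
Euclidean metric, in every $C^k$, where $0<\chi<1$. So the defect and its
derivatives are $O(n^{-\infty})$. After rescaling by a power of $n$, both
\eqref{normalised} and \eqref{pinching} hold on a time interval of
polynomial length. Apply Proposition \ref{stabprop} and Lemma
\ref{shortlemma}.
\end{proof}

\section{Cusps that deliver area}
\label{modelsect}

The aim of this section is the following model. It creates a prescribed
conformal factor $1+a$ along a whole tube, although on an enormous slab its
initial metric does not depend on $a$.

\begin{prop}
\label{modelprop}
Let $D'\Subset D''$ be discs centred at the origin of $\R^2$, and let
$a_*>0$. There are $p\geq2$ and, for large $n$, tame metrics $\bar g_n$ on
$\R^3$, Euclidean outside $D'\times\R$, with the following properties.

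Any path of $\bar g_n$-length less than $n$ that starts outside
$D'\times\R$ stays in the region where $\bar g_n\geq g_E/2$.

Moreover, let $a\in C_c^\infty(D',[0,a_*])$ and $\ka>0$. If $T$ is
sufficiently large, and then $n$ is sufficiently large, there are a tame
Ricci flow $G_n(t)$, $t\in[0,T/n^2]$, and a diffeomorphism $\Psi$ supported
in $D''\times\R$, such that:
\begin{compactenum}[(a)]
\item $G_n(0)=\bar g_n$ outside $D'\times\R$ and on the slab
$\{|z|\leq3n^p\}$;
\item each $|\grad^k\Rm|$ is bounded by a power of $n$;
\item $\Psi_*G_n(T/n^2)$ is tame and within $\ka$ of $(1+a)|dx|^2+dz^2$;
\item if a path $y:[0,T/n^2]\to\R^3$ has $|z(y(0))|\geq n^p$ and
$\int|\dot y|_{G_n(t)}dt\leq n^{-10p}$, then $|z(\Psi(y(T/n^2)))|\geq n$.
\end{compactenum}
\end{prop}

Property (d) prevents the flow from dragging distant points back along the
tube. It is needed for our final flows to be complete at positive times.

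For the rest of the section we multiply all lengths, and the coordinates, by
$n$. The time interval becomes $[0,T]$. Constants may depend on all the data
but not on $n$, and $o(1)$ refers to the limit $n\to\infty$.

\subsection{The initial metric}

A \emph{cell} is a unit square, centred at some $j\in\Z^2$, that lies in
$nD'$. Let $B_j$ be the concentric disc of radius $1/4$, and call the
complement $\B$ of these discs the \emph{base}. We define a metric
$u|dx|^2$, the same in every cell, with $u=1$ outside the cells.

On the base, $u$ is independent of $n$ and takes values in $[1/2,1]$. It
equals $1$ near the edges of the cell and $1/2$ near $\partial B_j$. In
place of $B_j$ we attach smoothly a rotationally symmetric disc
$ds^2+w(s)^2d\theta^2$, with $s$ increasing inwards and $|w'|\leq1$. It
consists of a collar, a neck and a bulb. The neck is $s\in[0,3n^2]$, and
there $\ln w$ is obtained from
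$$\ln\max\{w_0e^{-s},\,n^{-3},\,w_0e^{s-3n^2}\}$$
by smoothing its two corners at unit scale, where $w_0$ is a small constant.
The collar and bulb do not depend on $n$. The area of the neck converges as
$n\to\infty$, and we choose the area of the bulb so that the cell has area
$1+o(1)$.

Identify this disc conformally with $B_j$ by $dr/r=-ds/w$. Then
$u=w^2/r^2$, and $\partial_s\ln u=2(1+w')/w\geq0$. In particular $u\geq1/2$.

Fix a smooth function $\zeta\geq0$, supported in the bulb, with
$\int\zeta u\,dx=1$. Let $\alpha=a(j/n)\zeta$ on the cell centred at $j$.
Let $\be$ vanish on the base and where $s\leq n^2$, let it equal $-P\ln n$
where $s\geq2n^2$, and interpolate by a fixed monotone function of $s/n^2$.
The constant $P$ will be chosen in Section \ref{slabsect}, depending only on
$a_*$. Define
\begin{equation}
\label{initialmodel}
\bar g_n=u|dx|^2+e^{2\be}dz^2,\qquad
G(0)=(1+\alpha)u|dx|^2+e^{2\be}dz^2.
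\end{equation}
A path must travel a distance $n^2$ from the base to reach $\{\be\neq0\}$,
which proves the first assertion of the proposition. Each derivative of the
curvature of $G(0)$ is bounded independently of $n$, and its injectivity
radius is at least $n^{-3}/C$.

We first study the Ricci flow $G(t)$. Its initial metric will be altered on
a slab in Section \ref{slabsect}.

\subsection{Contracting the necks}

By symmetry, $G(t)$ remains a warped product. After pulling back by the flow
of $-\grad\be$, which preserves $z$, it takes the form
$\si(t)+e^{2\be(t)}dz^2$, where
\begin{equation}
\label{listflow}
\partial_t\si=-S\si+2Z,\qquad\Box\be=0.
\end{equation}
Here $K$ is the Gauss curvature of $\si$, $q=|\grad\be|^2$, $S=2K-q$, and
$Z$ is the trace-free part of $d\be\otimes d\be$. All operators in this
subsection are those of $\si(t)$. This is the system studied in
\cite{list,LS}. For any solution of $\Box v=0$, one computes
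\begin{equation}
\label{identities}
\begin{aligned}
\Box|\grad v|^2&=-2|\grad^2v|^2-2\langle\grad\be,\grad v\rangle^2,\\
\Box\lap v&=S\lap v-2\langle Z,\grad^2v\rangle
-2\lap\be\,\langle\grad\be,\grad v\rangle,\\
\Box S&=S^2+q^2+2(\lap\be)^2,\\
\Box|\grad^2\be|^2&\leq C(|K|+q)|\grad^2\be|^2.
\end{aligned}
\end{equation}
The curvature of $G$ is controlled by $|K|+|\grad^2\be|+q$. By the maximum
principle, there is a constant $C_0=1/t_0$ such that
\begin{equation}
\label{basicbounds}
S\geq-\frac1{t+t_0}\geq-C_0,\qquad|\grad\be|\leq b:=Cn^{-2}\ln n,\qquad
e^{-\be}\leq n^P.
\end{equation}

We use two more solutions of the heat equation. The first is $f$, with
$f(0)=-\ln[(1+\alpha)u]$, so that $\lap f=2K$ initially. The second is a
depth function $\rho\geq0$. Initially it vanishes on the base, is within $2$
of $s$ on the necks, is constant on the bulbs, and has $|\grad\rho|\leq1$.
This gradient bound is preserved, so $e^{\rho+t}$ and $e^{2\rho+4t}$ are
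supersolutions. Comparing at $t=0$, we obtain
\begin{equation}
\label{fbounds}
f\leq\ln2,\qquad|\grad f|\leq c:=Cn^3,\qquad|\grad f|\leq Ce^{\rho+2t},
\qquad|\be|\leq Ce^{\rho+t-n^2}\ln n.
\end{equation}

If $\be$ were constant, $f$ would be the potential in Hamilton's estimate
for $R+|\grad f|^2$ \cite{ham2D}. It is close enough to being one for the
same idea to work.

{\bf Claim 1:} For fixed $T$ and large $n$, the flow exists on $[0,T]$, with
$|\Rm[G]|\leq Cn^6$ and
\begin{equation}
\label{potential}
|S-\lap f|\leq o(1)\,(S+2C_0).
\end{equation}

\emph{Proof of Claim 1:}
Note that $b^2c\to0$. Let
$$Q=\pm(S-\lap f)+cq+\frac{b^2}{c}|\grad f|^2.$$
In $\Box Q$, the term $2\langle Z,\grad^2f\rangle$ is absorbed by
$-2(b^2/c)|\grad^2f|^2$. The terms containing $\lap\be$ or $q^2$ are
absorbed by $-2c|\grad^2\be|^2-2cq^2$. The total cost is $Cb^2c$. Since
$S\geq-C_0$, we find that
$$\Box Q\leq\pm S(S-\lap f)+Cb^2c\leq SQ+Cb^2c,\qquad Q(0)\leq Cb^2c.$$
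The function $\psi=e^{2C_0t}(S+2C_0)\geq C_0$ satisfies
$(\Box-S)\psi\geq4C_0^2$. Hence $Q\leq Cb^2c\,\psi$, which gives
\eqref{potential}.

It follows that $F:=S+2q+2|\grad f|^2$ satisfies
\begin{equation}
\label{Feq}
\Box F\leq S^2-2(\lap f)^2\leq C-\tfrac12S^2.
\end{equation}
Thus $|K|\leq Cn^6$. Then $|\grad^2\be|^2+Cn^6q$ is a subsolution, and so
$|\grad^2\be|\leq Cn^3$. These bounds allow the flow to be continued to time
$T$, and the claim is proved.

By \eqref{listflow}, $\si(t)$ is within a factor $1+Cb^2$ of
$\exp(-\int_0^tS)\,\si(0)$. By \eqref{potential} we have
$S\leq2\partial_tf+2C_0$. Since $f\leq\ln2$, and $f(0)\geq0$ on the base,
\begin{equation}
\label{baseequiv}
C^{-1}|dx|^2\leq\si(t)\leq C|dx|^2\qquad\text{on }\B.
\end{equation}
In each lattice square, take a translate $\chi$ of a fixed cut-off function
supported in the interior of $\B$. Then
$$\frac{d}{dt}\int\chi\rho\,dA
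=-\int\langle\grad\chi,\grad\rho\rangle\,dA-\int S\chi\rho\,dA
\leq C+C_0\int\chi\rho\,dA.$$
Together with $|\grad\rho|\leq1$ and \eqref{baseequiv}, this shows that
\begin{equation}
\label{rhobase}
\rho\leq C\quad\text{and hence}\quad|\grad f|\leq C\qquad\text{on }\B.
\end{equation}

{\bf Claim 2:} There is a time $T_1$, independent of $n$ and $T$, such that
for $t\in[T_1,T]$ every point is within distance $C$ of the base, $\si(t)$
has bounded geometry uniformly in $n$, and $\be\to0$ uniformly with all its
derivatives.

\emph{Proof of Claim 2:}
Let $\mathcal A(t)$ be the area of one of the discs $B_j$. By
\eqref{basicbounds},
$$\frac{d}{dt}\frac{\mathcal A}{t+t_0}
=-\frac1{t+t_0}\int_{B_j}\Big(S+\frac1{t+t_0}\Big)dA
\leq-\frac1{t+t_0}\int_{B_j}S_+\,dA.$$
Since $\mathcal A(0)\leq C$, there is a time before some fixed $T_0$ at
which $\int_{B_j}S_+\leq1$, and hence $\int_{B_j}K_+\leq\pi$.

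Huber's isoperimetric inequality \cite{huber} says that a topological disc
of area $\mathcal A'$ and perimeter $\ell$ has
$\ell^2\geq2(2\pi-\int K_+)\mathcal A'$. Filling in holes, we see that at
the time just found $\ell^2\geq2\pi\mathcal A'$ for every subdomain of
$B_j$. So a geodesic ball of radius $r$ in $B_j$ has area at least
$\pi r^2/2$, and the inradius of $B_j$ is bounded. It stays bounded, because
$\partial_t\si\leq(C_0+1)\si$.

For $t\geq T_0$, \eqref{rhobase} now gives $\rho\leq C$ everywhere. By
\eqref{fbounds}, $|\grad f|\leq C$ and $\sup|\be|\to0$. Then \eqref{Feq}
implies $\Box F\leq C-F^2/4$, so $|K|\leq C$ for $t\geq T_0+1$. For
$t'\geq T_0+1$, the function $(t-t')|\grad^2\be|^2+Cq$ is a subsolution on
$[t',t'+1]$. Hence $G$ has bounded curvature for $t\geq T_0+2$, and Shi's
estimates apply for $t\geq T_1:=T_0+3$. Finally, every point is a bounded
distance from a region of definite area, by \eqref{baseequiv}, so the
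injectivity radius is bounded below. This proves the claim.

{\bf Claim 3:} If a square of side $R$ is a union of lattice squares, then
its areas at times $0$ and $T_1$ differ by at most $CR+o(1)R^2$.

\emph{Proof of Claim 3:}
Let $\chi$ equal $1$ on the square and fall to $0$ within Euclidean distance
$1/8$. Then $\grad\chi$ is supported in $\B$. By \eqref{potential} and
\eqref{rhobase},
$$\Big|\frac d{dt}\int\chi\,dA\Big|
\leq\int|\grad\chi||\grad f|\,dA+o(1)\int\chi(S+2C_0)\,dA.$$
The first term is at most $CR$. Since $\partial_t\,dA=-S\,dA$, the time
integral of the second is $o(1)R^2$. This proves the claim.

\subsection{Spreading out the area}

\begin{lemma}
\label{homoglemma}
Given $C_1$ and $\ka>0$, there is $T_*$ with the following property. Let $U$
be a smooth solution of $\partial_tU=\lap\ln U$ on $\R^2\times[0,\infty)$,
with $C_1^{-1}\leq U\leq C_1$. Suppose there is a constant $\bar U$ such
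that the mean of $U(\cdot,0)$ over each coordinate square of side $R\geq1$
is within $C_1/R$ of $\bar U$. Then $|U-\bar U|\leq\ka$ for $t\geq T_*$.
\end{lemma}

\begin{proof}
Otherwise, translate and parabolically rescale a sequence of counterexamples
so that they fail at $(0,1)$. The equation is uniformly parabolic and in
divergence form, so a subsequence converges smoothly for $t>0$. Its limit,
again called $U$, has $U(0,1)\neq\bar U$. Testing the equation against
compactly supported functions shows that $U(t)\to\bar U$ weakly as
$t\downarrow0$.

Let $v=\int_0^t\ln(U/\bar U)\,dt$. Then $|v|\leq Ct$ and
$\lap v=U-\bar U$. So $\partial_tv$ is a bounded positive multiple of
$\lap v$, and the maximum principle gives $v\equiv0$. This is a
contradiction.
\end{proof}

The metric $\si(T_1)$ has Beltrami coefficient $O(b^2)$. Let
$\xi:(\R^2,\si(T_1))\to\mathbb C$ be the conformal diffeomorphism fixing $0$
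and $n$. Normalised quasiconformal maps depend holomorphically on the
Beltrami coefficient \cite{AB}, and are locally bounded when its norm is at
most $1/2$. By the Schwarz lemma, for any fixed $R$,
\begin{equation}
\label{xiclose}
|\xi(x)-x|\leq Cb^2n=o(1)\qquad\text{for }|x|\leq Rn.
\end{equation}

By Claim 2, the surface is covered by isothermal charts of a definite size,
and each is joined to a chart in the base by a chain of boundedly many
others. In the base, $|d\xi|$ is bounded above and below, by
\eqref{baseequiv}, \eqref{xiclose} and Koebe's distortion theorem. That
theorem carries these bounds along the chains. Thus
$\xi_*\si(T_1)=U_n|dx|^2$, where $\ln U_n$ and all its derivatives are
bounded for $|x|\leq Rn$.

Take any points $x_n$ with $x_n/n\to x_\infty$, and recentre the flows
$\xi_*\si(T_1+t)$ at $x_n$. By Claim 2, a subsequence converges smoothly to
a Ricci flow $U|dx|^2$, defined for all $t\geq0$. Its curvature is bounded
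on compact time intervals, so the maximum principle preserves the initial
bounds on $U$. The lattice square centred at $j$ has initial area
$1+a(j/n)+o(1)$. By Claim 3 and \eqref{xiclose}, Lemma \ref{homoglemma}
therefore applies with $\bar U=1+a(x_\infty)$, and with $C_1$ independent of
the points chosen.

Let $\Psi_0$ combine $\xi$ with the change of gauge leading to
\eqref{listflow}. It preserves $z$. We have shown that for large $T$, and
then large $n$,
\begin{equation}
\label{unpatched}
\big|\Psi_{0*}G(T)-\big[(1+a(x/n))|dx|^2+dz^2\big]\big|\leq\ka/2
\qquad\text{for }|x|\leq Rn.
\end{equation}

\subsection{Proof of Proposition \ref{modelprop}}
\label{slabsect}

We now remove $\alpha$ from a slab. The slab is extremely thin on the bulbs,
where $\alpha$ is supported, but the change of metric there need not be
small. We therefore make it in $m$ steps at well separated scales, where
$m\geq a_*\sup\zeta/\eta$.

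Fix an integer $N\geq100A$, and define
$$r_0=n^{-4},\qquad r_i=r_{i-1}^N,\qquad n^{-P}=r_m^2,\qquad
L_i=n^Pr_i,\qquad L=L_m=n^{p+1}.$$
These formulae determine $P$ and $p$. Let $\omega$ be an even cut-off
function, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. Let $G^i(t)$
be the Ricci flow starting from \eqref{initialmodel} with $\alpha$ replaced
by
$$\Big(1-\frac1m\sum_{l=1}^i\omega(z/L_l)\Big)\alpha.$$
Thus $G^0=G$. The flow of the proposition will be $G^m$, for which (a)
holds. All these flows, and all the diffeomorphisms below, respect the
reflection $z\mapsto-z$.

\emph{Existence.}
We show by induction that $G^i$ exists on $[0,T]$, with
$|\grad^k\Rm|\leq C_kr_i^{-2-k}$. For $i=0$ this follows from Claim 1 and
Shi's estimates.

For the inductive step write $r=r_{i-1}$, and take a small multiple of $r$
as the unit of length, so that $G^{i-1}$ satisfies \eqref{normalised} on an
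interval of length at most $r^{-3}$. The difference $G^i(0)-G^{i-1}(0)$ has
norm at most $2\eta$. Its support has volume at most $Cn^2r_i$ before
rescaling. Lemma \ref{shortlemma}, with weights increasing to $1$, and the
argument for \eqref{supfromL2} show that $|h|\leq r^{(N-4)/5}$ after one
unit of time. From then on Proposition \ref{stabprop} applies. In the
original units, we obtain $G^i=\vph_i^*(G^{i-1}+h_i)$, with
\begin{equation}
\label{layers}
\begin{aligned}
&\sup|\Rm[G^i]|\leq C'\eta/t+Cr_{i-1}^{-2}&&\text{for }t\leq r_{i-1}^2,\\
&\sup|\Rm[G^i]|\leq\sup|\Rm[G^{i-1}]|+1,\quad|h_i|\leq r_{i-1}^{N/10}
&&\text{for }t\geq r_{i-1}^2.
\end{aligned}
\end{equation}
Here $C'$ is universal. The doubling-time estimate covers times
$t\leq r_i^2/C$, and Shi's estimates complete the induction. This proves
(b).

\emph{The initial layer.}
On each interval $[r_l^2,r_{l-1}^2]$ with $l\leq i$, \eqref{layers} bounds
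the curvature of $G^i$ by $C'\eta/t+Cr_{l-1}^{-2}$. Therefore
$$\int_0^{r_0^2}\sup|\Rm[G^i]|\,dt\leq2C'\eta\ln(1/r_i)+C.$$
If $\eta$ is small enough, it follows that
\begin{equation}
\label{distortion}
r_i^{1/2}\,G(0)\leq G^i(t)\leq r_i^{-1/2}\,G(0)\qquad\text{for }t\leq r_0^2.
\end{equation}
Up to time $r_0^2$, the trajectories of $\vph_i$ have length at most
$Cr_{i-1}$ with respect to $G^{i-1}(t)$. So at that time, the composition
$\vph=\vph_1\circ\cdots\circ\vph_m$ moves points by $o(1)$ with respect to
$G(0)$, and
$$|\vph_*G^m(r_0^2)-G(r_0^2)|\leq Cr_0^{N/10}.$$

Let $y$ be a point with $|z(y)|\geq L/2$, and let $\la$ be the initial value
of $e^{\be}$ there. On the unit $G(0)$-ball about $y$, $e^\be$ is within a
factor $2$ of $\la$. If $\la L\geq1$, then $\vph$ changes the $z$ coordinate
of $y$ by $o(L)$. If $\la L<1$, we use instead that $y$ has $G(0)$-distance
at least $\la L/4$ from the plane $\{z=0\}$. This plane is preserved by
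$\vph$. By \eqref{distortion}, the distance of $\vph(y)$ from it is at least
$r_m^{1/4}\la L/8$, and this distance is at most $2\la|z(\vph(y))|$. Since
$L=1/r_m$, in both cases
\begin{equation}
\label{zlayer}
|z(y)|\geq L/2\quad\Longrightarrow\quad|z(\vph(y))|\geq n^3.
\end{equation}

\emph{Later times.}
Apply Proposition \ref{stabprop} once more, with background $G$, starting
from $\vph_*G^m(r_0^2)$. Writing $t'=t-r_0^2$, we get
$\vph_*G^m=\psi_t^*(G+h)$, where $\psi_t$ is the flow of $-W$ and
\begin{equation}
\label{later}
|\grad^kh|\leq r_0^{6}\min\{t',r_0^2\}^{-k/2}\qquad\text{for }k\leq2.
\end{equation}
Put $\Psi=\Psi_0\circ\psi_T\circ\vph$. Then (c) holds on $nD''\times\R$, by
\eqref{unpatched}.

A path as in (d) has, in the present units, $|z(y(0))|\geq L$ and length at
most $n^{-2P}$. By \eqref{distortion}, its $z$ coordinate changes by at most
$1$ before time $r_0^2$. So
$$\mathbf z(t):=z\big(\psi_t\circ\vph(y(t))\big)$$
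satisfies $|\mathbf z(r_0^2)|\geq n^3$, by \eqref{zlayer}. Since
$|dz|_{G(t)}\leq n^P$, it changes by $o(1)$ while $t'\leq r_m^6$.

By symmetry, $dz(W)$ vanishes where $z=0$. Its $z$ derivative is at most
$|\grad W|+|\grad\be||W|$. Hence
$$|\dot{\mathbf z}|\leq\sup(|\grad W|+|W|)\,|\mathbf z|+2n^P|\dot y|.$$
By \eqref{later}, the integral of the supremum over $t'\geq r_m^6$ is
$o(1)$. Thus $|\mathbf z(T)|\geq n^2$, which is (d).

\emph{Cutting off.}
Fix a closed annulus in $D''\setminus\overline{D'}$ surrounding $D'$, and
dilate it by $n$. On and outside it, all the flows $G^i$ are within
$O(n^{-\infty})$ of $g_E$ in every $C^k$, by Lemma \ref{flatlemma}. So near
the annulus, the flow of $-\grad\be$ tends smoothly to the identity, and by
\eqref{xiclose} so does $\xi$. The map $\psi_T\circ\vph$ moves points there
by $o(1)$, and is an isometry between metrics that tend to $g_E$ in $C^2$.
It therefore tends to the identity in $C^1$.

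We may thus interpolate linearly across the annulus between $\Psi$ and the
identity. The result is a proper local diffeomorphism of $\R^3$, hence a
diffeomorphism, and it satisfies (c) and (d) everywhere. \qed

\section{Changes of metric that the flow forgets}
\label{forgetsect}

\subsection{Relaxation}

Fix $\F$ as in Theorem \ref{mainthm}. A \emph{family} assigns to each flow
in $\F$ a metric that is tame relative to its initial metric, with bounds
uniform over $\F$. We denote a family by a typical member $g$, and
\emph{all bounds and limits are understood to be uniform over $\F$}. A
family is \emph{good} if its Ricci flows exist on $[0,1]$ with bounded
curvature. Fix compact domains $\Om_0\subset\Om$ and a point $o\in\Om_0$.

\begin{defn}
\label{relaxdef}
Families $g_j$ \emph{relax} to $g$ if they equal $g$ on a fixed
neighbourhood of $\Om_0$, and there are times $t_j\to0$ and diffeomorphisms
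$\Theta_j$ such that:
\begin{compactenum}[(i)]
\item for each $j$, the flow from $g_j$ exists with bounded curvature on
$[0,t_j]$, and $\Theta_{j*}g_j(t_j)$ is tame;
\item $\sup|\Theta_{j*}g_j(t_j)-g|\to0$;
\item $\Theta_j$ tends to the identity uniformly near $\Om_0$, and
$\Theta_j(\m\setminus\Om)$ lies within distance $o(1)$ of $\m\setminus\Om$.
\end{compactenum}
\end{defn}

For example, suppose that $g_j=g$ near $\Om_0$, that $|g_j-g|\leq\eta_0$,
and that $\sup_x\int_{B(x,1)}|g_j-g|^2\to0$. Then $g_j$ relaxes to $g$, by
Lemma \ref{L2lemma} with $r$ and $\ka$ tending slowly to zero.

\begin{lemma}
\label{approxlemma}
Suppose that $g_j$ relaxes to a good family $g$, and let $\ep>0$. For large
$j$, the family $\tilde g=g_j$ is good, and
\begin{compactenum}[(A)]
\item $\tilde g=g$ near $\Om_0$, and the two flows differ by at most $\ep$
in $C^k(\Om_0\times[0,1])$ for $k\leq1/\ep$;
\item $\tilde g(t)$ $\ep$-shadows $g(t)$, through a diffeomorphism that
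moves $o$ by at most $\ep$ with respect to $g(1)$;
\item $\dist_{\tilde g(t)}(o,\m\setminus\Om)\geq
\dist_{g(t)}(o,\m\setminus\Om)-\ep$ for $t\in[\ep,1]$.
\end{compactenum}
\end{lemma}

\begin{proof}
By Proposition \ref{stabprop} and Lemma \ref{shortlemma}, for $t\in[0,1]$ we
have
$$g_j(t_j+t)=(\vph_t\circ\Theta_j)^*(g(t)+h(t)).$$
Here $h\to0$ uniformly, and $\vph_t$ moves points by $o(1)$. For any fixed
$\tau>0$, both $h$ and $W$ tend to zero with all derivatives for $t\geq\tau$.
This gives (C), and gives (B) with $\Phi=\vph_\tau\circ\Theta_j$ for small
$\tau$.

Near $\Om_0$, pseudolocality bounds all derivatives of $g_j(t)$ on some
interval $[0,2\tau]$, independently of $j$. For fixed $t\in(0,\tau]$, the
map $\vph_t\circ\Theta_j$ is there an isometry between metrics with uniform
derivative bounds. It tends to the identity uniformly, and hence smoothly.
So $g_j(t)-g(t)\to0$ smoothly near $\Om_0$, and the derivative bounds make
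this uniform on $[0,\tau]$. For later times, (A) follows from (B) and the
smooth convergence of $\Phi$ to the identity near $\Om_0$.
\end{proof}

We call a modification of a good family \emph{harmless} if it can be made so
that the result is good and (A), (B) and (C) hold with arbitrarily small
$\ep$. A finite succession of harmless modifications is harmless, provided
that each error is chosen after the preceding modifications have been fixed.

Our first example changes a metric at will near a sparse set of lines. Fix a
cut-off function $\chi$, equal to $1$ on $[0,1/2]$ and to $0$ on
$[1,\infty)$.

\begin{lemma}
\label{nestedlemma}
Let $\ga_0=g,\ga_1,\ldots,\ga_m$ be tame metrics on a tube
$\overline D\times\R$ disjoint from $\Om_0$, with
$|\ga_l-\ga_{l-1}|\leq3\eta$. Let $Y_n$ be a $1/n$-separated subset of a
fixed compact subset of $D$, and put
$\chi_l=\chi(n\mu^{-l}\dist(x,Y_n))$. Then
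$$g+\sum_{l=1}^m\chi_l(\ga_l-\ga_{l-1})$$
relaxes to $g$ as $\mu\to0$ and $n\to\infty$, at any relative rate. The same
holds for finitely many disjoint tubes, and for half-infinite tubes near
whose ends the $\ga_l$ coincide.
\end{lemma}

\begin{proof}
Let $g^l$ be the metric obtained by stopping the sum at $l$. It satisfies
the hypotheses on $g$ in Lemma \ref{L2lemma} at the scale $r_l=\mu^l/(Cn)$.
The difference $g^l-g^{l-1}$ has norm at most $3\eta$, and is supported on a
fraction at most $C\mu^2$ of any ball of radius $r_{l-1}$.

Suppose that the flow from $g^m$ has come within $o(1)$ of $g^l$, up to a
diffeomorphism. By Lemma \ref{L2lemma}, after a further time at most
$r_{l-1}^2$ it is within $o(1)$ of $g^{l-1}$, up to a further diffeomorphism
that moves points by at most $r_{l-1}$. Descend from $l=m$ to $l=1$.
\end{proof}

\subsection{Putting a primitive change into tubes}

\begin{defn}
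A metric $g$ is a \emph{primitive change} of $\hat g$ if
$$g=\hat g+a\,(\hat g-\nu\otimes\nu),$$
where the \emph{amplitude} $a$ is smooth and compactly supported, with
$0\leq a\leq\eta$, and $\nu$ is a smooth one-form of unit $\hat g$-length
near $\supp a$.
\end{defn}

In the next lemma, $X$ consists of a compact domain containing $\Om$ in its
interior, with finitely many solid half-cylinders attached. Tameness on $X$
refers to a metric that is a product on the half-cylinders.

Call a tube in $X$ \emph{simple} if it misses $\Om$, or if it crosses
$\partial\Om$ transversally and each of its lines $\{x\}\times\R$ meets
$\Om$ in one compact interval with $0$ in its interior. Call an open set
$O\subset X$ \emph{accessible} if each point of $O\setminus\partial\Om$ can
be joined within $O$, by a path that never passes into $\Om$ from outside,
to a thinner solid half-cylinder contained in $O$.

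\begin{lemma}
\label{tubelemma}
Let $g$ be a primitive change of a tame metric $\hat g$ on $X$, with
amplitude supported in an accessible open set $O$. Let $\ka>0$. Then there
are a tame metric $\hat g'$, equal to $\hat g$ outside $O$, with
$|\hat g'-\hat g|\leq\ka$; finitely many disjoint simple tubes
$\overline{D_i}\times\R\subset O$ that are flat for $\hat g'$; and functions
$a_i\in C_c^\infty(D_i,[0,\eta])$, such that
$$g':=\hat g'+\sum_ia_i(x)|dx|^2\qquad\text{satisfies}\qquad
\sup_y\int_{B(y,1)}|g'-g|^2\leq\ka.$$
The set $O$ stays accessible if we remove finitely many disjoint closed
subtubes, parallel to the axes, from the interiors of these tubes.
\end{lemma}

\begin{proof}
It suffices to obtain errors $C\ka$. Consider a small coordinate cube in
$\{a>0\}\setminus\partial\Om$, in which $\hat g$, $\nu$ and $a$ are within
$\ka$ of the Euclidean metric, the third coordinate differential and a
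constant $\bar a\leq\eta$, respectively. We describe it in rescaled
coordinates, as $[-2,2]^3$.

For large even $k$, take an arc that runs alternately up and down all the
segments $\{(i/k,j/k)\}\times[0,1]$, $0\leq i,j\leq k$, row by row. It
passes from each segment to an adjacent one through a fixed smooth U-turn
scaled by $1/k$. Its first and last segments do not depend on $k$. Continue
them, independently of $k$, to obtain an embedded line in $O$ whose two ends
run straight along the half-cylinders. By accessibility, we can make it miss
$\Om$, or cross $\partial\Om$ transversally exactly twice.

This line has curvature at most $Ck$ and normal injectivity radius at least
$1/(Ck)$. Take Fermi coordinates, with a parallel normal frame, on the tube
of radius $\theta/k$ about it, where $\theta=\ka/C$. For large $k$ the tube
is simple, and $\hat g$ is within $\ka$ of the flat product there. Replace
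$\hat g$ by that product on the concentric tube of radius $(1-\ka)\theta/k$,
and interpolate. Let $a_i$ take values in $[0,\bar a]$ and equal $\bar a$ on
all but a fraction $C\ka$ of the cross-section.

The parts of the tube around the straight segments fill a fraction at least
$\theta^2/C$ of the cube. On them, $|g'-g|^2$ has mean at most $C\ka$. The
rest of the tube meets each unit ball in a volume that tends to zero as
$k\to\infty$.

By Vitali's theorem, finitely many disjoint such cubes cover half the volume
of $\{a>0\}$. Treat them in turn, letting each line avoid the other cubes
and the earlier tubes. This is possible because thin tubes disconnect
neither $O\cap\Om$ nor $O\setminus\Om$, and we can always leave room in the
half-cylinders. The same remark gives the last assertion of the lemma.

Repeat the procedure in the part of $\{a>0\}$ outside the tubes. Each round
removes a fixed fraction of its volume, so after finitely many rounds less
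than $\ka$ remains. For the $i$-th tube we choose $k$ so large that, apart
from its straight segments, it has volume less than $2^{-i}\ka$ in each unit
ball.
\end{proof}

\section{Pushing the differences to infinity}
\label{proofsect}

\subsection{Enlarging the region of agreement}

Call a compact connected smooth domain \emph{full} if each component of its
complement is unbounded and has connected boundary. Every compact set lies
in a full domain: enclose it in a connected domain, add the bounded
complementary components, and join boundary components by thickened arcs.

\begin{prop}
\label{stepprop}
Let $g$ be a good family whose metrics all coincide near a full domain
$\Om_0\ni o$, and let $\ep,\ell>0$. Then there are an arbitrarily large full
domain $\Om_1$ and a good family $\tilde g$ whose metrics all coincide near
$\Om_1$, such that (A) and (B) hold and
\begin{equation}
\label{far}
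\dist_{\tilde g(t)}(o,\m\setminus\Om_1)\geq\ell
\qquad\text{for }t=0\text{ and for }t\in[\ep,1].
\end{equation}
The same holds for $\Om_0=\emptyset$, without the assertions involving $o$.
\end{prop}

\begin{proof}
\emph{Step 1: A common lower metric.}
Choose a metric $\ga_*$ that equals all the members of $g$ on a
neighbourhood of $\Om_0$, and equals $g_*$ outside a compact set. Choose a
smooth $\phi:\m\to[0,1]$ that vanishes near a slightly larger full domain
$\Om_0'$, and equals $1$ wherever some member differs from $\ga_*$. For a
large constant $\Lambda$, let
$$\ga=e^{-2\Lambda\phi}\ga_*.$$
This metric is complete. Each member can be written
$\ga(e^{\phi H}\cdot,e^{\phi H}\cdot)$, where
$H=\Lambda I+\frac12\ln(\ga_*^{-1}g)$. By hypothesis (iii) and tameness, we
can fix $\Lambda$ so that
\begin{equation}
\label{cone}
\tfrac12(\operatorname{tr}H)I-H>0
\end{equation}
everywhere, for every member.

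The flows $g(t)$ are bounded below by a multiple of $g_*$. So for any
sufficiently large full domain $\Om$,
\begin{equation}
\label{chooseOm}
\dist_\ga(o,\m\setminus\Om)\geq2\ell+4,\qquad
\dist_{g(t)}(o,\m\setminus\Om)\geq\ell+2\quad\text{for }t\in[0,1].
\end{equation}
We will make the members agree on $\Om$ by finitely many harmless
modifications. Let $\Om'$ be $\Om$ with a collar added.

\emph{Step 2: Reduction to finitely many metrics.}
The members are precompact in $C^\infty_{loc}$. So we can divide them into
finitely many classes, each as close as we wish to a representative on a
neighbourhood of $\Om'$. Using a fixed cut-off, replace each member by its
representative near $\Om'$. This is a uniformly small change, so it is
harmless.

For each flow in $\F$ and each component of $\m\setminus\Om'$, take a
geodesic ray of the original initial metric that realises the distance to
$\Om'$. By hypothesis (i), these rays have tubular neighbourhoods of a
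uniform radius. The boundary of the component is compact and connected. We
can therefore alter the rays in a collar, with uniform bounds, so that they
and their tubular neighbourhoods all begin in the same way. This gives
uniformly tame embeddings into $\m$, one for each member, of a fixed space
$X$ consisting of $\Om'$ with half-cylinders attached. They are all the
identity on $\Om'$.

On the half-cylinders, join the pull-back of each member to that of its
representative by linear interpolation in small steps, and apply Lemma
\ref{nestedlemma} along the axes. After this harmless modification, and
after thinning the half-cylinders, the members induce only finitely many
metrics on $X$. From now on we work in $X$.

\emph{Step 3: A tree of metrics.}
We claim that each of these metrics is reached, by finitely many primitive
changes supported in $\operatorname{int}\Om'\setminus\Om_0'$, from a metric
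that equals $\ga$ on $\Om$.

Multiply $\phi$ by a cut-off that equals $1$ on $\Om$ and is supported in
$\operatorname{int}\Om'$. Write the product as a finite sum of small smooth
functions $\theta\geq0$, each supported in a small ball. The endomorphisms
$e^{\theta H}$ commute, so it suffices to realise a single one of them. We
work in a local orthonormal frame, transported by the preceding factors, so
that the matrix of $H$ is unchanged.

Any positive definite $3\times3$ matrix is a positive combination of six
matrices $v_lv_l^T$, with $|v_l|=1$, that form a basis of the symmetric
matrices. Apply this to \eqref{cone}. On a small ball we obtain
$H=\sum c_l\Pi_l$, with $c_l>0$, where the projections $\Pi_l=I-v_lv_l^T$
again form a basis. By the implicit function theorem, for small $\theta$ the
equation
$$|e^{\theta H}v|^2=|e^{s_6\Pi_6}\cdots e^{s_1\Pi_1}v|^2
\qquad\text{for all }v$$
has a smooth solution $s_l=\theta(c_l+O(\theta))\geq0$. Successive partial
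products differ by primitive changes, of amplitudes $e^{2s_l}-1$. This
proves the claim.

Choose one of the starting metrics as a root, and join the others to it by
linear interpolation in small steps. We obtain a finite rooted tree, whose
vertices are tame metrics on $X$, with the following properties.
\begin{compactenum}[(T1)]
\item Adjacent vertices differ by at most $2\eta$. An edge is either
\emph{primitive}, meaning that the child is a primitive change of the
parent, or \emph{idle}, meaning that the two agree on $\Om$. On any path
from the root, the idle edges come first.
\item There are finitely many disjoint simple \emph{finished} tubes, at
present none, and they are flat for every vertex. All members agree on the
parts of these tubes in $\Om$. Outside them, each member equals on $X$ a
vertex assigned to it.
\item The complement $O$ of $\Om_0'$ and the finished tubes in
$\operatorname{int}X$ is accessible, and contains the supports of all the
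amplitudes.
\item Every vertex is strictly greater than $\ga/2$ on $\Om$.
\end{compactenum}

\emph{Step 4: Removing an edge.}
Suppose there is a primitive edge. Then there is one that joins a parent
$\hat g$ to a leaf. Call the members assigned to this leaf \emph{active},
and the others \emph{passive}. Delete the leaf and assign the active members
to $\hat g$. We restore (T2), and keep the other properties, by three
harmless modifications.

First, apply Lemma \ref{tubelemma} to the deleted edge. Write
$\hat g'=\hat g(J\cdot,J\cdot)$, with $J$ positive and symmetric. Pull back
every vertex, every form $\nu$ and every passive member by the bundle map
$J$. This preserves (T1), and preserves (T4) when $\ka$ is small. Replace
the active members on $O$ by $g'$. As $\ka\to0$ the new families relax to
the old one, by the example after Definition \ref{relaxdef}.

Second, we confine the $a_i$ to much thinner tubes, and make these flat for
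the passive members. In each $D_i$, let $Y_n=\supp a_i\cap n^{-1}\Z^2$, and
let $\chi_l$ be as in Lemma \ref{nestedlemma}, with $m$ the number of
vertices of the tree. Write each vertex as $\hat g'+\de_1+\cdots+\de_k$,
where the $\de_l$ are the increments along the path to it from $\hat g'$.
Replace it by
$$\hat g'+\sum_{l=1}^k(1-\chi_{m+1-l})\,\de_l,$$
and change the passive members accordingly.

Wherever an increment survives, those nearer to $\hat g'$ are unaltered. So
each new vertex is pointwise a convex combination of two adjacent old ones.
Idle edges stay idle, and primitive edges stay primitive, with smaller
amplitudes. Thus (T1) and (T4) persist. All vertices now equal the flat
metric $\hat g'$ near the closed tubes of radius $r=\mu^{m+1}/n$ about the
lines $Y_n\times\R$. We call these the \emph{thin} tubes. By Lemma
\ref{nestedlemma}, we can fix $\mu$ so that the error for the passive
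members is as small as we wish, for all large $n$.

For the active members, replace $a_i$ by
$$a_i'(x)=\sum_{y\in Y_n}\frac{a_i(y)}{(nr)^2}\,
\vartheta\Big(\frac{x-y}{r}\Big),$$
where $\vartheta\geq0$ is smooth, has integral $1$, and is supported in the
disc of radius $1/2$. To see that this is harmless, consider the Ricci flow
from $(1+a_i')|dx|^2$ on $\R^2$, with lengths multiplied by $n$. Its
conformal factor solves a uniformly parabolic equation, and is bounded with
all derivatives independently of $n$ and of time. Limits of its translates
have periodic initial data, whose mean is the corresponding value of
$1+a_i$. By Lemma \ref{homoglemma}, at time $T/n^2$ in the original units
the flow is as close as we wish to $(1+a_i)|dx|^2$, if $T$ and then $n$ are
large. By Corollary \ref{gluecor}, the new active members relax to the
previous ones as $n\to\infty$. We fix a large $n$, and the letter is now
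free again.

Third, we insert the model. Let $D$ be the cross-section of a thin tube. In
it, every member has the form $(1+a)|dx|^2+dz^2$, where $a$ is $a_i'$ for
active members and $0$ for passive ones. Choose concentric discs
$$\supp a\subset D'\Subset D''\Subset D'''\Subset D,$$
a cut-off $\chi\in C_c^\infty(D,[0,1])$ equal to $1$ near $\overline{D'''}$,
and one bound $a_*$ for all the functions $a$. In each thin tube, replace
each member by the corresponding $G_n(0)$ from Proposition \ref{modelprop}.

If the tube meets $\Om$, we also pull back by the shear
$$\Sigma(x,z)=\big(x,\;z+n^p\chi(x)\tau(z)\big).$$
Here $\tau$ is smooth, odd and nondecreasing, and equals $\pm1$ outside an
interval $I$ with $\overline D\times I\subset\Om$. For large $n$, the shear
maps the part of the tube in $\Om$ into $\{|z|\leq3n^p\}$. By property (a),
all members equal $\Sigma^*\bar g_n$ on that part.

These families relax to the previous one, along suitable sequences $\ka\to0$
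and $T,n\to\infty$. Indeed, apply Corollary \ref{gluecor} to each member,
made flat in the thin tubes, and put
$\Theta=\Psi\circ\vph_{T/n^2}\circ\Sigma$. Conditions (i) and (ii) of
Definition \ref{relaxdef} follow from (b) and (c), and $\Theta$ tends to the
identity near $\Om_0$.

It remains to follow a point outside $\Om$. If it lies in $D'''\times\R$,
its trajectory stays where $\chi=1$. When the tube misses $\Om$, there is
nothing more to check. When the tube meets $\Om$, the shear sends the point
to $\{|z|\geq n^p\}$. By (d), its image under $\Theta$ then has $|z|\geq n$,
and so lies outside $\Om$. Any other point is moved by $\Sigma$, if at all,
outwards along its line. It stays outside $\Om$ because the tube is simple.
It is then moved a distance $o(1)$ by $\vph$, and is fixed by $\Psi$. This
proves (iii).

We fix a large $n>\ell+2$ and declare the thin tubes finished. Properties
(T1)--(T4) now hold again, with one primitive edge fewer.

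\emph{Step 5: Conclusion.}
After finitely many repetitions only idle edges remain, and so all members
agree on $\Om$. We choose the errors so that (A), (B) and (C) hold for the
whole process, with $\ep\leq1$. By \eqref{chooseOm}, the distance from $o$
to $\m\setminus\Om$ is then at least $\ell+1$ for $t\in[\ep,1]$.

Suppose that at $t=0$ some path in $\Om$ from $o$ to $\partial\Om$ had
length less than $\ell+1$. Apply all the shears to it. The new path runs
from $o$ out of the interior of $\Om$, and has the same length for the
metric given by the models $\bar g_n$ in the finished tubes and by the root
elsewhere. By the first assertion of Proposition \ref{modelprop} and by
(T4), that metric is at least $\ga/4$ along the part of the path in $\Om$.
This contradicts \eqref{chooseOm}.

Finally, let $\Om_1$ be $\Om$ with a sufficiently thin collar removed.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

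Let $g^0$ be the family of initial metrics of $\F$. Apply Proposition
\ref{stepprop} repeatedly, starting from the empty set, and fix $o$ in the
first domain produced. At the $k$-th stage take $\ell=k$, and an error
$\ep_k\leq2^{-k}$ chosen after the earlier stages. We obtain good families
$g^k$ and full domains $\Om_k$ exhausting $\m$. The members of $g^k$
coincide near $\Om_k$, and are never changed there again. They therefore
converge to a single smooth metric $g_0$.

Fix a flow in $\F$. By (A), the corresponding flows $g^k(t)$ converge
smoothly on compact subsets of $\m\times[0,1]$ to a Ricci flow $\tilde g(t)$
with $\tilde g(0)=g_0$. If the errors decrease fast enough, then
$\tilde g(t)\geq\frac14g^k(t)$ on $\Om_k$. By \eqref{far}, for $k\geq2$,
$$\dist_{\tilde g(t)}(o,\m\setminus\Om_k)\geq k/2
\qquad\text{for }t=0\text{ and for }t\in[\ep_k,1].$$
Hence $\tilde g(t)$ is complete for every $t\in[0,1]$. Given $\tau>0$,
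property (B) bounds the curvature of $g^k(t)$ on $[\tau,1]$ independently of
$k$, and the bound passes to the limit.

Let $\Phi^k$ be the composition of the diffeomorphisms given by (B) in the
first $k$ stages. If the errors decrease fast enough, the flows
$\Phi^k_*g^k(t)$ converge uniformly on $\m\times[\ep,1]$, with all
derivatives, to a limit $\hat g(t)$ that satisfies the inequalities of
Definition \ref{shadowdef}. We may also arrange that
\begin{equation}
\label{tail}
|\hat g(1)-\Phi_*^kg^k(1)|\leq2^{-k}.
\end{equation}
The points $\Phi^k(o)$ stay bounded. The $\Phi^k$ are thus isometries
between two sequences of metrics that converge smoothly to complete limits,
and a subsequence converges to a diffeomorphism $\Phi$ with
$\Phi_*\tilde g(t)=\hat g(t)$. \qed

\subsection{Proof of Theorem \ref{universalthm}}

We apply Theorem \ref{mainthm} to very large dilations of all tame metrics.
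The error made at any one stage is concentrated near finitely many rays, and
so it disappears when we scale back down.

Fix a mollifier $\vartheta$ on $\R^3$ and a small $c>0$, and put
$w=2(1+|x|^2)^{1/8}$. Let $\F$ consist of the Ricci flows from all tame
metrics $g$ with
$$|\partial^kg|_g\leq c\,\|\partial^k\vartheta\|_{L^1}\quad(k\geq1),
\qquad w^{-2}g_E\leq g\leq w^2g_E.$$
For small $c$ these flows exist on $[0,1]$ and satisfy (i) and (ii). They
satisfy (iii) with the complete metric $g_*=w^{-6}g_E$. Let $g_0$ be the
metric constructed above, with $\ep=\eta$.

Now let $g(t)$ be a tame flow, and write $g=g(0)$. By Proposition
\ref{stabprop}, as in the proof of (B), we may replace $g$ by its
mollification at a small scale. After a linear change of coordinates, we may
also assume that $g=g_E$ at the origin. Let $g_\la$ have components
$g_{ij}(x/\la)$, so that it is isometric to $\la^2g$. For large $\la$ its
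flow belongs to $\F$. Let $\tilde g_\la(t)$ be the corresponding flow from
$g_0$, and let $\hat g_\la=\Phi_*\tilde g_\la(1)$. This metric is tame, and
$|\hat g_\la-g_\la|\leq\eta_0$ for large $\la$.

{\bf Claim:}
$\displaystyle\sup_x\la^{-3}\int_{B(x,\la)}|\hat g_\la-g_\la|^2\to0$
as $\la\to\infty$.

\emph{Proof of Claim:}
By \eqref{tail}, it suffices to prove this with $\Phi^k_*g^k(1)$ in place of
$\hat g_\la$, for each fixed $k$. The first $k$ stages change the initial
metric only on a set $Y_\la$, consisting of a fixed compact set and bounded
neighbourhoods of a fixed number of minimising rays of $g_\la$. They involve
finitely many modifications, whose bounds are independent of $\la$. Away
from $Y_\la$, the diffeomorphisms used in them are compositions of flows of
DeTurck vector fields.

Take $\la\to\infty$, and points whose distance from $Y_\la$ tends to
infinity. Recentred at these points, all the initial metrics involved
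subconverge to the same constant metric. By uniqueness for tame solutions,
so do, one after another, all the Ricci and Ricci--DeTurck flows involved.
Hence the diffeomorphisms converge to the identity, and
$\Phi^k_*g^k(1)-g_\la\to0$ at these points.

So for each $\de>0$ there is $R$ such that, for large $\la$, this difference
is at most $\de$ outside the $R$-neighbourhood of $Y_\la$. That
neighbourhood meets a ball of radius $\la$ in volume $O(\la)$, and the claim
follows.

Scale $\hat g_\la$ down by the factor $\la$. By the claim and Lemma
\ref{L2lemma}, the resulting metrics relax to $g$. By the proof of (B), for
large $\la$ their Ricci flows exist on $[0,T]$ and shadow $g(t)$ as closely
as we wish. Continue $\tilde g_\la$ beyond time $1$ by the corresponding
flow of bounded curvature. The initial unit of time becomes $\la^{-2}$ after
rescaling, so $\la^{-2}\tilde g_\la(\la^2t)$ $\ep$-shadows $g(t)$ when $\la$
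is large. \qed

\end{document}
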